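\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\begin{flushleft}
\noindent\rule{\textwidth}{0.3pt}
\textbf{\textsf{\LARGE On positive harmonic functions\\[2mm] for stationary random conductances}}
\noindent\rule{\textwidth}{0.3pt}
\end{flushleft}
\begin{center}
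Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We show that stationary conductances on $\Z^d$ with $\omega\in L^p$, $p\ge1$, and $1/\omega\in L^q$ admit no non-constant positive harmonic function if $(d-3)(1/p+1/q)\le 2$, and we construct counterexamples for all other exponents. In dimension three it suffices that $\omega$ is integrable, and $\omega$ may vanish.
\end{abstract}

\section{Introduction}

Liouville's theorem has a one-sided form, which says that a positive harmonic function on $\R^d$ is constant. A space or graph on which this holds is said to have the \emph{strong Liouville property}. There are two classical ways to establish it. The argument of Choquet and Deny (\cite{CD}), extended by Margulis to nilpotent groups (\cite{Ma}), compares an extremal harmonic function with its translates and therefore requires exact symmetry. The argument by Harnack's inequality, due to Moser (\cite{Mo}) and, for graphs, to Delmotte (\cite{De}), needs no symmetry but requires uniform ellipticity.

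The random conductance model has neither feature. Each nearest-neighbour edge $\{x,y\}$ of $\Z^d$ carries a random weight $\omega(x,y)\ge0$, the law of $\omega$ is invariant under translations, and a function $h$ is harmonic if
\[ Lh(x):=\sum_{y}\omega(x,y)\,\big(h(y)-h(x)\big)=0\quad\text{for all }x. \]
For \emph{bounded} harmonic functions, stationarity is an adequate substitute for symmetry. The entropy method of Avez and Kaimanovich--Vershik (\cite{Av,KV}) shows that they are constant as soon as $\omega$ is integrable (see \cite{BC,BDKY}). For \emph{positive} harmonic functions, the known results go through Harnack's inequality on large scales. Barlow proved it for supercritical Bernoulli percolation (\cite{Ba}). For general ergodic environments with
\begin{equation}\label{eq:moments}
\omega(e)\in L^p(\PP)\quad\text{and}\quad 1/\omega(e)\in L^q(\PP)\quad\text{for every edge }e,
\end{equation}
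it was obtained by Andres, Deuschel and Slowik for $1/p+1/q<2/d$ (\cite{ADS}). Bella and Sch\"affner relaxed this condition to $1/p+1/q<2/(d-1)$ (see \cite{BS1}, and \cite{BS2,BS3} for the lattice). As far as local regularity is concerned, the exponent $2/(d-1)$ cannot be raised, by the examples of Franchi, Serapioni and Serra Cassano (\cite{FSS}). The Liouville theorems for degenerate environments in \cite{BFO,Ng} assume subquadratic growth and so do not cover an arbitrary positive function. To the best of our knowledge, it has remained open which integrability the strong Liouville property itself requires, and whether it holds for the clusters of every invariant percolation on $\Z^3$.

We answer both questions. It turns out that the property survives well beyond the range of Harnack's inequality. For $d\ge4$, $p\in[1,\infty]$ and $q\in(0,\infty]$, it holds in every stationary environment satisfying \eqref{eq:moments} if and only if
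\begin{equation}\label{eq:threshold}
\frac1p+\frac1q\le\frac{2}{d-3}.
\end{equation}
Sufficiency, including the case of equality, is Theorem~\ref{thm:high}, and necessity is Theorem~\ref{thm:example}. In particular, first moments of $\omega$ and $1/\omega$ are enough on $\Z^4$, but not on $\Z^5$. In dimension three no lower bound on the conductances is needed, and the lattice plays no role. Every unimodular random network with integrable conductances and at most cubic growth has the strong Liouville property (Theorem~\ref{thm:cubic}). This applies to all clusters of all translation invariant percolations on $\Z^3$ (Corollary~\ref{cor:three}).

The proofs work with the Martin kernel $G(x,z)/G(o,z)$, where $G$ is the Green function, and regard it as a function of the pole $z$. If there is a non-constant positive harmonic function, then for a positive fraction of the vertices $x$ there is an unbounded set $A(x)$ of poles $z$ such that $\log G(\cdot,z)$ has a definite gradient at $x$. On the other hand, Moser's logarithmic estimate shows that a given pole belongs to $A(x)$ for only $O(R^{d-2})$ vertices $x$ within distance $R$. By mass transport, $A(o)$ therefore has codimension at least two (Proposition~\ref{prop:small}). For cubic growth, this leaves room for a path but not for its neighbourhoods, which contradicts the Martin representation. For $d\ge4$ and under \eqref{eq:threshold}, a set of codimension two is too thin to support a subharmonic function of finite energy which decays only polynomially, whereas an entropy argument shows that $A(o)$ supports such a function.

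\section{Random networks}

A \emph{network} is a connected, locally finite graph with symmetric weights $\omega(x,y)>0$ on its edges. We put $\omega(x,y)=0$ if $x$ and $y$ are not adjacent, and write $B(x,R)$ for the closed ball in the graph metric. Set
\[ \pi(x):=\sum_y\omega(x,y),\qquad \cE(f,g):=\sum_{\{x,y\}}\omega(x,y)\big(f(x)-f(y)\big)\big(g(x)-g(y)\big), \]
where the second sum runs over unoriented edges. We abbreviate $\cE(f):=\cE(f,f)$ and $\pi(B):=\sum_{x\in B}\pi(x)$. A positive function $g$ with $Lg\le0$ is \emph{superharmonic}, and it satisfies
\begin{equation}\label{eq:local}
\omega(x,y)\,g(y)\le\pi(x)\,g(x).
\end{equation}
The letters $C$ and $c$ stand for positive deterministic constants which may change from line to line.

\paragraph{The Green function.} The following facts can be found in \cite[Chapters 2 and 9]{LP}. On a recurrent network, all positive superharmonic functions are constant. A network is transient if and only if $f(x)^2\le C\cE(f)$ for some vertex $x$, some $C$ and all finitely supported $f$. In this case, let $\cD_0$ be the completion of the finitely supported functions with respect to $\cE$. This is a space of functions, and it is stable under $f\mapsto f_+$ and $f\mapsto\min(f,1)$. The Green function $G$ is symmetric and positive, and
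\begin{equation}\label{eq:reproducing}
G(\cdot,z)\in\cD_0,\qquad -LG(\cdot,z)=\1_{\{z\}},\qquad \cE(G(\cdot,z),f)=f(z)\quad\text{for } f\in\cD_0 .
\end{equation}
In particular, $f(z)^2\le G(z,z)\cE(f)$. For a recurrent network we set $G=\infty$.

\paragraph{The Martin kernel.} In a transient network with root $o$, let $K(x,z):=G(x,z)/G(o,z)$. By \eqref{eq:local}, every sequence $z_n\to\infty$ has a subsequence along which $K(\cdot,z_n)$ converges pointwise to a positive harmonic function. A positive harmonic function $h$ with $h(o)=1$ is \emph{minimal} if every positive harmonic function which is bounded by a multiple of $h$ is itself a multiple of $h$. We need two results from Martin boundary theory (see \cite[Chapter 7]{Wo}).
\begin{enumerate}
\item[(M1)] Every positive harmonic function with value $1$ at $o$ is an average of minimal ones.
\item[(M2)] If $h$ is minimal, there is a nearest-neighbour path $(z_n)$ which tends to infinity and satisfies $K(\cdot,z_n)\to h$ pointwise. In fact, almost every path of the $h$-process has this property.
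\end{enumerate}

\paragraph{Unimodularity.} A random rooted network is \emph{unimodular} if it satisfies the mass transport principle
\[ \E\sum_zF(o,z)=\E\sum_xF(x,o) \]
for every measurable function $F\ge0$ of the isomorphism class of a network with two marked vertices. In such a network, a property which holds at some vertex with positive probability also holds at the root with positive probability (\cite{AL}).

If $\omega\ge0$ is a stationary environment on $\Z^d$, we call the components of the graph $\{e:\omega(e)>0\}$ its \emph{clusters}. The cluster of $o=0$ is unimodular. If $\omega$ is integrable, then $\pi(B(o,R))=O(R^d)$ almost surely, by the ergodic theorem.

\section{Oscillation of the Martin kernel}

Throughout this section we consider a unimodular random network with $\pi(B(o,R))=O(R^d)$ almost surely, where the implied constant may be random. Let $\epsilon\in(0,1)$.

\begin{definition}
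A vertex $x$ is \emph{regular} if the network is transient and $\pi(B(x,R))\le\epsilon^{-1}R^d$ for all $R\in\N$. For regular $x$, set
\[ A(x):=\big\{z: G(x',z)>(1+\epsilon)G(x,z)\text{ for some }x'\text{ with }\omega(x,x')\ge\epsilon\big\}, \]
and set $A(x):=\emptyset$ otherwise. Let $\Omega_\epsilon$ be the event that $o$ is regular and has a neighbour $o'$ with
\[ \omega(o,o')\ge\epsilon\quad\text{and}\quad\limsup_{z\to\infty}K(o',z)>1+2\epsilon . \]
\end{definition}

The first lemma reduces the strong Liouville property to these events.

\begin{lemma}\label{lem:reduction}
If $\PP(\Omega_\epsilon)=0$ for all $\epsilon$, then the strong Liouville property holds almost surely. On $\Omega_\epsilon$, there is a minimal harmonic function $h$ with $h(o')>1+2\epsilon$.
\end{lemma}

\begin{proof}
Suppose that a non-constant positive harmonic function exists. Then the network is transient, and by (M1) there are a minimal $h$ and neighbours $x,x'$ with $h(x')>h(x)$. By (M2), the network rooted at $x$ belongs to $\Omega_\epsilon$ for all small $\epsilon$. If this happens with positive probability, unimodularity gives $\PP(\Omega_\epsilon)>0$ for some rational $\epsilon$.

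On $\Omega_\epsilon$, some limit of Martin kernels exceeds $1+2\epsilon$ at $o'$. By (M1), so does some minimal function.
\end{proof}

Both Liouville theorems rest on the next estimate. It is important that it allows an arbitrary weight.

\begin{proposition}\label{prop:small}
There is a constant $C_\epsilon$, depending only on $\epsilon$ and $d$, with the following property. If $m(z)\ge0$ is a measurable function of the network rooted at $z$, then for all $R\in\N$,
\[ \E\sum_{z\in A(o)\cap B(o,R)}m(z)\le C_\epsilon\,R^{d-2}\;\E\,m(o). \]
\end{proposition}

\begin{proof}
Fix a transient network and a vertex $z$, and put $g:=G(\cdot,z)$. For finitely supported $\eta$, \eqref{eq:reproducing} and an expansion on each edge give
\[ 0\le\cE(g,\eta^2/g)=\cE(\eta)-\sum_{\{x,y\}}\omega(x,y)\,g(x)g(y)\Big(\frac{\eta(x)}{g(x)}-\frac{\eta(y)}{g(y)}\Big)^2 . \]
Let $\eta$ be $1$ on $B(z,2R)$, $0$ outside $B(z,4R)$, and linear in the distance to $z$ in between. This yields the discrete form of Moser's logarithmic estimate,
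\begin{equation}\label{eq:moser}
\sum_{\{x,y\}\subset B(z,2R)}\omega(x,y)\frac{(g(x)-g(y))^2}{g(x)g(y)}\le\frac{\pi(B(z,4R))}{4R^2}.
\end{equation}
Each $x\in B(z,R)$ with $z\in A(x)$ provides an edge $\{x,x'\}$ which contributes at least $\epsilon^3/2$ to the left hand side. Different vertices $x$ provide different edges, because $x$ is the endpoint at which $g$ is smaller. If there is at least one such $x$, then it is regular, and hence $\pi(B(z,4R))\le\pi(B(x,5R))\le\epsilon^{-1}(5R)^d$. Therefore,
\[ \#\{x\in B(z,R):z\in A(x)\}\le C_\epsilon R^{d-2}. \]
It remains to apply the mass transport principle to $F(x,z):=m(z)\1_{A(x)\cap B(x,R)}(z)$.
\end{proof}

\section{The strong Liouville theorem for networks of cubic growth}

For $d=3$, Proposition~\ref{prop:small} says that $A(o)$ grows at most linearly. We show that on $\Omega_\epsilon$, minimality forces it to be larger.

\begin{theorem}\label{thm:cubic}
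Consider a unimodular random network with $\E\,\pi(o)<\infty$ and $\pi(B(o,R))=O(R^3)$ almost surely. Then, almost surely, every positive harmonic function is constant.
\end{theorem}

\begin{remark}
Without unimodularity, the conclusion holds for quadratic growth, since such networks are recurrent. It fails for cubic growth, as two copies of $\Z^3$ joined by an edge show.
\end{remark}

\begin{proof}
Fix $\epsilon$ and a large number $J$. Given $\ell,M\in\N$, call a vertex $z$ \emph{thick} if $|B(z,\ell)|\ge J\ell$ and $\pi(x)\le M\omega(x,y)$ for all neighbours $x,y\in B(z,\ell)$. Otherwise call it \emph{thin}. We first show that $\ell$ and $M$ can be chosen such that
\begin{equation}\label{eq:thin}
\PP(\text{the network is transient and }o\text{ is thin})\le1/J .
\end{equation}
The function which decreases linearly from $1$ at $o$ to $0$ at distance $n$ gives $1/G(o,o)\le n^{-2}\pi(B(o,n))$. Since $B(o,n)\subset B(x,2n)$ for $x\in B(o,n)$, mass transport yields
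\begin{align*}
\E\big[\pi(B(o,n));\,|B(o,2n)|<2Jn\big]&=\E\big[\pi(o)\,\#\{x\in B(o,n):|B(x,2n)|<2Jn\}\big]\\
&\le2Jn\,\E\,\pi(o).
\end{align*}
Hence $\E[1/G(o,o);\,|B(o,2n)|<2Jn]\to0$. As $1/G(o,o)>0$ on transient networks, the probability that the network is transient and $|B(o,2n)|<2Jn$ tends to zero. We obtain \eqref{eq:thin} by choosing first $\ell=2n$ and then $M$ large.

Set $m(z):=1+J$ if the network is transient and $z$ is thin, and $m(z):=1$ otherwise. Then $\E\,m(o)\le2$.

Now suppose that $\Omega_\epsilon$ occurs, and let $h$ be as in Lemma~\ref{lem:reduction}. By (M2), for all large $r$ there is a vertex $y_r$ at distance $r$ from $o$ such that $K(\cdot,y_r)\to h$. In particular, $y_r\in A(o)$ for large $r$. If $y_r$ is thick and $z\in B(y_r,\ell)$, then \eqref{eq:local}, applied to the functions $G(x,\cdot)$, shows that
\[ K(\cdot,z)\le M^{2\ell}K(\cdot,y_r). \]
Every limit of such kernels $K(\cdot,z)$ as $r\to\infty$ is therefore bounded by $M^{2\ell}h$, and so it equals $h$. Consequently, $B(y_r,\ell)\subset A(o)$ whenever $y_r$ is thick and $r$ is large.

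Let $N_1$ and $N_2$ be the numbers of large $r\le R-\ell$ for which $y_r$ is thin and thick, respectively. A vertex belongs to at most $2\ell+1\le3\ell$ of the balls $B(y_r,\ell)$. Thus
\[ \sum_{z\in A(o)\cap B(o,R)}m(z)\ge\max\Big(JN_1,\frac{JN_2}{3}\Big)\ge\frac J4(N_1+N_2), \]
and $(N_1+N_2)/R\to1$. Fatou's lemma and Proposition~\ref{prop:small} give $J\,\PP(\Omega_\epsilon)\le8C_\epsilon$. Since $J$ is arbitrary, $\PP(\Omega_\epsilon)=0$, and Lemma~\ref{lem:reduction} applies.
\end{proof}

\section{The strong Liouville theorem in higher dimensions}

In this section $d\ge4$. We write $Q_r:=\{z\in\Z^d:|z|_\infty\le r\}$ and $\Sigma_r:=Q_r\setminus Q_{r-1}$.

\begin{theorem}\label{thm:high}
Let $\omega$ be a stationary environment on $\Z^d$ which satisfies \eqref{eq:moments} with $p\in[1,\infty]$, $q\in(0,\infty]$ and $1/p+1/q\le2/(d-3)$. Then, almost surely, every positive harmonic function is constant.
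\end{theorem}

By decreasing $q$, we may and do assume that $1/p+1/q=2/(d-3)$. The proof combines a lower bound for the Green function with an upper bound on the set $A(0)$.

\subsection{A lower bound for the Green function}

Any polynomial bound will do, but it has to hold at every point of a large box. We derive it from the quantitative form of the entropy method in \cite{BDKY}.

\begin{lemma}\label{lem:green}
There is $a<\infty$ such that, with probability tending to one as $R\to\infty$,
\[ \pi(z)\ge R^{-a}\quad\text{and}\quad G(0,z)\ge R^{-a}\quad\text{for all }z\in Q_R . \]
\end{lemma}

\begin{proof}
By Markov's inequality there is $a_0$ such that, with probability tending to one, all edges in $Q_R$ have conductance at least $R^{-a_0}$. This gives the first bound.

Let $P$ be the lazy walk, that is, $P(x,x)=1/2$ and $P(x,y)=\omega(x,y)/(2\pi(x))$ for $y\ne x$. Write $P^n_x:=P^n(x,\cdot)$, let $H$ denote Shannon entropy, and put $H_n:=\E[\pi(0)H(P_0^n)]$. Then $0\le H_n\le C\log(2n+1)$. By stationarity and reversibility, $H_n=\E[\pi(0)\sum_yP(0,y)H(P^n_y)]$. The difference $H(P_0^{n+1})-\sum_yP(0,y)H(P_y^n)$ is the $P(0,\cdot)$-average of the relative entropies of $P^n_y$ with respect to $P_0^{n+1}$. Pinsker's inequality therefore gives
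\[ \E\Big[\pi(0)\sum_yP(0,y)\|P^n_y-P^{n+1}_0\|_1^2\Big]\le2(H_{n+1}-H_n). \]
The sum includes $y=0$, so the triangle inequality yields
\[ \E\sum_y\omega(0,y)\|P^n_y-P_0^n\|_1^2\le8(H_{n+1}-H_n). \]
For each $N$, there is $n<N$ for which the right hand side is at most $CN^{-1/2}$. For this $n$, with probability tending to one as $R\to\infty$, every edge $\{x,y\}$ in $Q_R$ satisfies
\[ \|P^n_x-P^n_y\|_1^2\le R^{d+1+a_0}N^{-1/2}. \]
Let $N$ be a sufficiently large fixed power of $R$. Summing along paths, we get $\|P^n_0-P^n_z\|_1\le1$ for all $z\in Q_R$, which means that $\sum_y\min(P^n(0,y),P^n(z,y))\ge1/2$. By reversibility and the Cauchy--Schwarz inequality,
\[ 2G(0,z)\ge\frac{P^{2n}(0,z)}{\pi(z)}=\sum_y\frac{P^n(0,y)P^n(z,y)}{\pi(y)}\ge\frac1{4\pi(Q_N)}. \]
Finally, $\pi(Q_N)\le N^{d+1}$ with probability tending to one.
\end{proof}

\subsection{Decay on thin sets}

Fix $\epsilon\in(0,1)$ and define
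\[ m(z):=1+\pi(z)^p+\sum_{y\sim z}\omega(z,y)^{-q}, \]
where a term with infinite exponent is omitted. Then $\E\,m(0)<\infty$, and in all cases
\begin{equation}\label{eq:m}
\pi(z)\le Cm(z)^{1/p},\qquad \omega(z,y)^{-1}\le Cm(z)^{1/q}\quad\text{for } y\sim z .
\end{equation}
We measure the size of the cross-sections of $A(0)$ by
\[ S_r:=A(0)\cap\Sigma_r,\qquad M_r:=\sum_{z\in S_r}m(z)^{1/\theta},\qquad\text{where }\theta:=\frac{d-3}{d-1}\in(0,1). \]
As in \cite{BS1,BS2}, Sobolev's inequality will be applied on spheres instead of balls.

\begin{lemma}\label{lem:sobolev}
If $M_r\le r^{d-1}$, then every $w:\Sigma_r\to[0,\infty)$ which vanishes outside $S_r$ satisfies
\[ \sum_{z\in\Sigma_r}\pi(z)w(z)^2\le CM_r^{2/(d-1)}\sum_{\{x,y\}\subset\Sigma_r}\omega(x,y)(w(x)-w(y))^2 . \]
\end{lemma}

\begin{proof}
Define $s$ and $s^*$ by
\[ \frac1s=\frac12+\frac{\theta}{2q},\qquad\frac1{s^*}=\frac12-\frac\theta{2p}. \]
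Since $\theta(1/p+1/q)=2/(d-1)$, we have $1\le s\le2<d-1$ and $1/s-1/s^*=1/(d-1)$. The set $\Sigma_r$ is a union of $2d$ faces, each of which is a cube of side $2r+1$ in $\Z^{d-1}$. As $|S_r|\le M_r\le r^{d-1}$, the function $w$ vanishes on at least half of each face. The Sobolev inequality on a discrete cube gives $\|w\|_{s^*}\le C\|\nabla w\|_s$, where the norms refer to counting measure on the vertices and edges of $\Sigma_r$. Every edge on which $\nabla w\ne0$ has an endpoint in $S_r$. Hence, by \eqref{eq:m} and H\"older's inequality,
\[ \sum\pi w^2\le CM_r^{\theta/p}\|w\|^2_{s^*},\qquad\|\nabla w\|_s^2\le CM_r^{\theta/q}\sum\omega\,(\nabla w)^2 . \]
The three estimates together prove the lemma.
\end{proof}

For $\delta\in(0,1)$, call a radius $r\in[2^k,2^{k+1})$ \emph{good} if $M_r\le(\delta2^k)^{d-1}$. Let $\cG_k$ be the event that at least half of the radii in $[2^k,2^{k+1})$ are good.

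\begin{lemma}\label{lem:good}
For every $\delta$, we have $\PP(\cG_k)\to1$ as $k\to\infty$.
\end{lemma}

\begin{proof}
For $t>0$, the triangle inequality in $\ell^{1/\theta}$ and $\|\cdot\|_{1/\theta}\le\|\cdot\|_1$ give
\[ M_r^\theta\le t|S_r|^\theta+\sum_{z\in S_r}m(z)\1_{\{m(z)>t\}}. \]
Put $R:=2^k$. We apply Proposition~\ref{prop:small} on $B(0,2dR)$ with the weights $1$ and $m\1_{\{m>t\}}$. Together with Jensen's inequality, this shows that
\[ \frac1R\sum_{r=R}^{2R-1}\E\,M_r^\theta\le Ct\,R^{\theta(d-3)}+CR^{d-3}\,\E[m(0);\,m(0)>t]. \]
Since $t$ is arbitrary, the left hand side is $o(R^{d-3})$. A radius which is not good has $M_r^\theta>(\delta R)^{d-3}$, so the expected proportion of such radii tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
By Lemma~\ref{lem:reduction}, it suffices to derive a contradiction from $\PP(\Omega_\epsilon)>0$. On $\Omega_\epsilon$, set
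\[ v:=G(o',\cdot)-(1+\epsilon)G(0,\cdot),\qquad w:=v_+ . \]
Then $w\in\cD_0$, and $w$ vanishes outside $A(0)$. By Lemma~\ref{lem:reduction} and (M2), for every large $r$
\begin{equation}\label{eq:lower}
\text{there is }z\in\Sigma_r\text{ with }w(z)\ge\epsilon\,G(0,z).
\end{equation}

We bound $w$ from above by an energy decay argument of Saint-Venant type (cf.\ \cite{To}). Let $E_r$ be the contribution to $\cE(w)$ of the edges with at least one endpoint outside $Q_{r-1}$. Then $E_r-E_{r+1}$ is the contribution of the edges inside $\Sigma_r$ and of those between $\Sigma_{r-1}$ and $\Sigma_r$.

For $r\ge2$, the function $f:=w\1_{\Z^d\setminus Q_{r-1}}$ belongs to $\cD_0$ and vanishes at $0$ and $o'$. Hence $\cE(v,f)=0$ by \eqref{eq:reproducing}. On edges with both endpoints outside $Q_{r-1}$, we have $\nabla v\,\nabla f\ge(\nabla w)^2$. For $x\in\Sigma_r$ and $y\in\Sigma_{r-1}$, we have $(v(y)-v(x))w(x)\le(w(y)-w(x))w(x)$. It follows that
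\[ E_{r+1}\le\sum_{x\in\Sigma_r,\,y\in\Sigma_{r-1}}\omega(x,y)\,(w(y)-w(x))\,w(x)\le\Big(\sum_{\Sigma_r}\pi w^2\Big)^{1/2}(E_r-E_{r+1})^{1/2}. \]
If $r\in[2^k,2^{k+1})$ is good, then Lemma~\ref{lem:sobolev} gives
\begin{equation}\label{eq:sphere}
\sum_{\Sigma_r}\pi w^2\le C(\delta2^k)^2(E_r-E_{r+1}),
\end{equation}
and therefore $E_{r+1}\le(1+c\,\delta^{-1}2^{-k})^{-1}E_r$. Consequently, there is $k_0=k_0(\delta)\ge1$ such that
\[ E_{2^{k+1}}\le e^{-c/\delta}E_{2^k}\quad\text{on }\Omega_\epsilon\cap\cG_k\text{ for }k\ge k_0, \]
where $c$ does not depend on $\delta$.

By Lemmas~\ref{lem:green} and \ref{lem:good}, the following three statements hold simultaneously with probability tending to one as $n\to\infty$: the event $\cG_n$ occurs, at least $n/2$ of the events $\cG_k$ with $k_0\le k<n$ occur, and the bounds of Lemma~\ref{lem:green} hold for $R=2^{n+1}$. Hence there is an environment in $\Omega_\epsilon$ for which they hold for infinitely many $n$. For large such $n$, we apply \eqref{eq:lower} and \eqref{eq:sphere} to a good radius in $[2^n,2^{n+1})$ and obtain
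\[ \epsilon^2\,2^{-3a(n+1)}\le C\,4^n\,e^{-cn/(2\delta)}\,\cE(w). \]
If $\delta$ is chosen small enough in terms of $a$ and $c$, this fails for large $n$.
\end{proof}

\section{Applications and examples}

We first record what the two theorems say in low dimensions and about the Green function.

\begin{corollary}\label{cor:three}
Let $\omega\ge0$ be a stationary and integrable environment on $\Z^3$, for instance the indicator of a translation invariant bond percolation. Then, almost surely, every cluster has the strong Liouville property. The same holds on $\Z^4$ if $\omega$ and $1/\omega$ are integrable.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:cubic} to the cluster of each vertex of $\Z^3$, and Theorem~\ref{thm:high} with $d=4$ and $p=q=1$.
\end{proof}

\begin{corollary}
Under the assumptions of Theorem~\ref{thm:cubic} or Theorem~\ref{thm:high}, almost surely on the event of transience, $G(x,z)/G(y,z)\to1$ as $z\to\infty$ for all vertices $x,y$.
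\end{corollary}

\begin{proof}
Every limit of Martin kernels is positive and harmonic, and hence equal to $1$.
\end{proof}

It remains to show that \eqref{eq:threshold} cannot be weakened.

\begin{theorem}\label{thm:example}
Let $d\ge4$, $p\in[1,\infty]$ and $q\in(0,\infty]$ with $1/p+1/q>2/(d-3)$. There is a stationary and ergodic environment on $\Z^d$ which satisfies \eqref{eq:moments} and almost surely admits an unbounded positive harmonic function.
\end{theorem}

The environment consists of well conducting, insulated wires in a medium of unit conductance. Thin conducting regions are the standard source of irregular solutions (\cite{FSS}), and randomly shifted hierarchies of periodic patterns were used for other counterexamples in \cite{BBT}. In our example the wires form infinitely many one-ended trees. A current enters one of them from infinity and flows out into the medium, mostly at the leaves. Its potential is finite because the leaves of a single tree form a set of dimension slightly less than $d-2$.

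\begin{proof}
Put $n:=d-2\ge2$. Choose $\vartheta\in(0,d-3)$ with $\vartheta(1/p+1/q)>2$. Then choose an even integer $b\ge4$ so large that $D:=n-\log_b2$ satisfies $D>\vartheta+1$. Set
\[ \alpha:=\vartheta/p,\qquad\beta:=\vartheta/q,\qquad\gamma:=D+1-\alpha . \]
Since $\alpha\le\vartheta$ and $\alpha+\beta>2$, we have
\begin{equation}\label{eq:parameters}
\gamma>2,\qquad1+\gamma-\beta<D,\qquad\alpha-1>-\beta .
\end{equation}

\emph{Step 1: an abstract forest.} For a word $\ell=(\ell_0,\dots,\ell_{k-1})\in\{0,1\}^k$, $k\ge0$, let
\[ I_\ell:=\Big\{t\in\Z: t\equiv\sum_{i<k}\ell_ib^i+2b^k \pmod{b^{k+1}}\Big\}. \]
These sets are pairwise disjoint, as one sees from the position of the first digit $2$. A \emph{$k$-cell} is a translate of $\{0,\dots,b^{k+1}-1\}^n$ by an element of $b^{k+1}\Z^n$. The points of $I_\ell^n\subset\Z^n$ are the \emph{nodes} of level $k$ with label $\ell$. Each $k$-cell contains exactly one of them.

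Let $x$ be such a node and let $\iota\in\{0,1\}$ be the parity of $\lfloor x_n/b^{k+1}\rfloor$. The \emph{parent} $x'$ of $x$ is the node with label $(\ell,\iota)$ in the $(k+1)$-cell containing $x$. Every node of positive level has $b^n/2=b^D$ children.

\emph{Step 2: embedding in $\Z^d$.} For a node $x$ of level $k$ and $i,j\in\Z$, we call $(x,ni,j)\in\Z^d$ a \emph{hub} of level $k$. Its parent is the hub $(x',n(i+1),j)$. The \emph{route} from the hub to its parent is the following lattice path. For $a=1,\dots,n$ in turn, move in direction $a$ until the $a$-th coordinate equals $x'_a$, and then take one step in direction $n+1$. A vertex of the route, other than the last one, has the form
\[ (x_1',\dots,x'_{a-1},t,x_{a+1},\dots,x_n,\;ni+a-1,\;j),\qquad t\text{ between }x_a\text{ and }x'_a . \]
Such a vertex determines $a$, $i$ and $j$. It also determines the label of $x'$, through its first coordinate if $a\ge2$ and through its $n$-th coordinate if $a=1$. Its first $n$ coordinates lie in the $(k+1)$-cell of $x'$, so it determines $x'$ and hence the rest of the route. Each of these vertices $z$ therefore has a well defined successor $z^+$ and a well defined level, namely $k$. The routes form a forest, and following successors from a hub leads through all of its ancestors.

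We now dilate the forest by the factor $2$. The midpoint of an edge receives the level of the vertex from which the edge starts, and we keep the notation $z^+$. Let $W\subset\Z^d$ be the complement of the dilated forest. Two vertices of the forest are adjacent in $\Z^d$ only if one is the successor of the other. The set $W$ contains all vertices with at least two odd coordinates and all vertices with odd last coordinate.

Routes which start at level $k$ have length at most $Jb^k$, for some constant $J$. The hubs of level $k$ have density at most $2^kb^{-nk}=b^{-Dk}$. Hence
\begin{equation}\label{eq:density}
\text{the vertices of level }k\text{ have density at most }Cb^{(1-D)k}.
\end{equation}
We refer to hubs of level $0$ as \emph{leaves}. For a hub $y$ of level $k\ge1$, let $T_y$ be the set of vertices of level less than $k$ whose first iterated successor of level $k$ is $y$. Then $T_y$ contains exactly $b^{Dk}$ leaves and at most $Cb^{D(k-j)}b^j$ vertices of level $j$. As $y$ runs through the ancestors of a leaf, the sets $T_y$ increase to the tree $T$ of that leaf.

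\emph{Step 3: the conductances.} For a vertex $z$ of level $k$, let $t(z)\in[1,Jb^k]$ be the number of steps from $z$ to the end of its route, and set
\[ u(z):=b^{\gamma(k+1)}\Big(1-\frac{t(z)}{2Jb^k}\Big). \]
Since $b^\gamma\ge2$, we have
\[ 1\le u(z)\le Cb^{\gamma k},\qquad cb^{(\gamma-1)k}\le u(z^+)-u(z)\le Cb^{\gamma k}. \]
Edges inside $W$ receive conductance $1$. Edges between $W$ and a vertex of level $k$ receive conductance $b^{-\beta k}$. Let
\[ \lambda(z):=u(z)\sum_{x\in W}\omega(z,x)\le Cb^{(\gamma-\beta)k}. \]
By \eqref{eq:parameters}, every hub $y$ of level $k\ge1$ satisfies
\begin{equation}\label{eq:leak}
\sum_{z\in T_y}\lambda(z)\le C\sum_{j<k}b^{D(k-j)}b^{(1+\gamma-\beta)j}\le Cb^{Dk}.
\end{equation}
Let $F(z)$ be the sum of $\lambda$ over $z$ and all its iterated predecessors. If $z$ has level $k$, then $F(z)\le Cb^{Dk}$, by \eqref{eq:leak} applied to the hub at the end of its route. Moreover, $F(z)\ge b^{Dk}$, because the sum includes at least $b^{Dk}$ leaves and $\lambda\ge1$ at every leaf. We complete the definition of $\omega$ by
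\[ \omega(z,z^+):=\frac{F(z)}{u(z^+)-u(z)}\in\big[cb^{(\alpha-1)k},\,Cb^{\alpha k}\big]. \]
By \eqref{eq:parameters}, every edge $e$ at a vertex of level $k$ then satisfies
\begin{equation}\label{eq:bounds}
cb^{-\beta k}\le\omega(e)\le Cb^{\alpha k}.
\end{equation}

The part of the construction which belongs to levels at most $k$ has period $N_k:=2nb^{k+3}$ in every coordinate. The whole construction can therefore be translated by an element $\xi$ of the compact group $\varprojlim(\Z/N_k\Z)^d$, and all of the above properties are preserved. We choose $\xi$ according to Haar measure. As $\Z^d$ is dense in this group, the resulting environment is stationary and ergodic. Since $\sum_kb^{(1-D+\vartheta)k}<\infty$, the estimates \eqref{eq:density} and \eqref{eq:bounds} give \eqref{eq:moments} for finite exponents. If $p=\infty$ or $q=\infty$, then $\alpha=0$ or $\beta=0$, respectively, and \eqref{eq:bounds} is the required uniform bound.

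\emph{Step 4: the capacity of the leaves.} We claim that, for every finite set $S$ of leaves of one tree $T$ and every finitely supported $f$,
\begin{equation}\label{eq:capacity}
\Big(\sum_{x\in S}f(x)\Big)^2\le C\,|S|\,\cE(f).
\end{equation}
Any two leaves of $T$ have a common ancestor. So their last two coordinates agree, and for each $k$ their ancestors of level $k$ have the same label. Hence each (dilated and translated) $k$-cell accounts for at most $b^{Dk}$ leaves of $T$, and for $x\in S$,
\[ \sum_{\tilde x\in S}(1+|x-\tilde x|)^{2-d}\le C\sum_{k\ge0}b^{Dk}b^{-nk}=C\sum_{k\ge0}2^{-k}. \]
Put $\mathbf e:=(1,\dots,1)$. The points $x+\mathbf e$, $x\in S$, lie in a translate of $2\Z^d$ whose subdivided edges are contained in $W$. The Green function of the standard lattice is $O((1+|x-\tilde x|)^{2-d})$. Applying \eqref{eq:reproducing} and the Cauchy--Schwarz inequality in that lattice, we obtain \eqref{eq:capacity} with $f(x+\mathbf e)$ in place of $f(x)$.

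Next, join each $x\in S$ to $x+\mathbf e$ by a path of $d$ edges whose first step is in direction $d$. These paths are disjoint and consist of edges of conductance $1$. Thus $\sum_{x\in S}(f(x)-f(x+\mathbf e))^2\le d\,\cE(f)$, and \eqref{eq:capacity} follows. In particular, the network is transient, and \eqref{eq:capacity} extends to $f\in\cD_0$.

\emph{Step 5: the harmonic function.} For a subset $U$ of the forest, define
\[ \sigma_U(x):=\1_W(x)\sum_{z\in U}\omega(z,x)u(z),\qquad G\sigma_U:=\sum_xG(\cdot,x)\sigma_U(x). \]
Let $T$ be a tree. For $z\in T$, the choice of the conductances gives
\[ L(u\1_T)(z)=F(z)-\sum_{\tilde z:\,\tilde z^+=z}F(\tilde z)-\lambda(z)=0 . \]
No other tree is adjacent to $T$, so $L(u\1_T)=\sigma_T$ on all of $\Z^d$. Hence
\[ h:=u\1_T+G\sigma_T \]
is positive, harmonic and unbounded, provided that $G\sigma_T$ is finite. By \eqref{eq:local}, it suffices to show finiteness at one vertex.

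Let $y$ be a hub of level $k\ge1$, let $t>0$, and put $f:=\min(G\sigma_{T_y}/t,1)\in\cD_0$. By \eqref{eq:reproducing} and \eqref{eq:leak},
\[ \cE(f)\le t^{-1}\cE(G\sigma_{T_y},f)=t^{-1}\sum_x\sigma_{T_y}(x)f(x)\le Cb^{Dk}/t . \]
By \eqref{eq:capacity}, the inequality $G\sigma_{T_y}>t$ can therefore hold on at most a fraction $C/t$ of the $b^{Dk}$ leaves in $T_y$. Let each leaf at which it holds distribute a unit mass evenly over the leaves in $T_y$. For fixed $k$ the sets $T_y$ are disjoint, so no vertex receives more than $C/t$. If $0$ is a leaf, let $y_k$ denote its ancestor of level $k$. By stationarity, the expected masses sent and received at $0$ agree, and hence
\[ \PP\big(0\text{ is a leaf and }G\sigma_{T_{y_k}}(0)>t\big)\le C/t . \]
We let $k\to\infty$ and then $t\to\infty$. By monotone convergence and stationarity, almost surely $G\sigma_T$ is finite at the leaves of $T$, for every tree $T$. This completes the proof.
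\end{proof}

\begin{remark}
For bounded conductances, the two theorems place the threshold at $q=(d-3)/2$. In particular, Corollary~\ref{cor:three} fails on $\Z^4$ without an assumption on $1/\omega$, and Theorem~\ref{thm:cubic} fails for quartic growth. Growth exponents strictly between $3$ and $4$ are not treated here.
\end{remark}

\end{document}
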